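\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\wt}{\widetilde}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Cont}{\mathrm{Cont}}
\newcommand{\ph}{\operatorname{ph}}
\newcommand{\id}{\mathrm{id}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title{Contact homeomorphisms lose touch with smooth structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct closed contact manifolds which are contact homeomorphic but not diffeomorphic, in dimensions $33$ and $35$ and in every odd dimension at least $45$. Thus a topological contact manifold may have more than one smoothing. The examples come from implanting a $7$-torsion family of diffeomorphisms of $\R^{12}$ along a Legendrian sphere in a Darboux ball. The homeomorphism is produced by a self-similar infinite swindle, and the smooth structures are distinguished using Sullivan's $KO$-orientation.
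\end{abstract}

\maketitle

\section{Introduction}

Although contactomorphisms are defined by a condition on first derivatives, a diffeomorphism which is a $C^0$-limit of contactomorphisms is again a contactomorphism. This counterpart of the Eliashberg--Gromov theorem goes back to Eliashberg \cite{El}; see M\"uller and Spaeth \cite{MS} and M\"uller \cite{Mu} for proofs. It gives meaning to the notion of a contact homeomorphism, namely a homeomorphism which is locally a uniform limit of contact embeddings. A topological contact manifold is then a manifold glued from Darboux charts by such maps.

There is by now a fair amount of information about what $C^0$-limits of contactomorphisms do to submanifolds. Dimitroglou Rizell and Sullivan \cite{DRS} showed that the image of a closed Legendrian is Legendrian whenever it is smooth, and Usher \cite{Us} proved rigidity results for coisotropics. In the flexible direction, Stoki\'c \cite{St} mapped an isotropic curve to a transverse one. We are concerned with the corresponding question for the ambient manifold.

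\begin{quest} \label{q:main}
If two closed contact manifolds are contact homeomorphic, must they be contactomorphic? Equivalently, does a closed topological contact manifold have at most one smoothing?
\end{quest}

To our knowledge, this question has remained open in high dimensions. Courte \cite{Co} showed that a different weakening of contactomorphism, an exact symplectomorphism of symplectizations, does not remember the diffeomorphism type. His examples are distinguished by Reidemeister torsion, so they are not even homeomorphic.

\subsection{The main result}

The answer to Question \ref{q:main} is no, and the failure is already visible in the underlying smooth manifolds.

\begin{thm}[= Theorem \ref{thm:main_body}] \label{thm:main}
In dimensions $33$ and $35$, and in every odd dimension at least $45$, there are closed contact manifolds $M$ and $M'$ which are not diffeomorphic, together with a contact homeomorphism $h \colon M' \to M$. Moreover:
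\begin{itemize}
\item $M$ is the boundary of a subcritical Weinstein domain;
\item $h$ is a smooth contactomorphism away from a closed isotropic submanifold;
\item the lift of $h$ to the universal covers is a uniform limit of contactomorphisms;
\item $M$ and $M'$ have contactomorphic $7$-fold covers.
\end{itemize}
\end{thm}

\begin{cor}
For a homeomorphism of closed contact manifolds, being a uniform limit of contactomorphisms is not a local property.
\end{cor}

\subsection{Building the homeomorphism}

We obtain $M'$ from $M$ by replacing a tube around an isotropic nilmanifold $Z$ by a different contact manifold. We call such a replacement an insertion. The standard neighborhood of $Z$ carries a contact vector field which contracts it onto $Z$, so an insertion can be made as thin as we please. An expanding self-covering of $Z$ can be used to shrink it in the remaining directions.

\begin{thm}[= Theorem \ref{thm:swindle}] \label{thm:swindle_intro}
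An insertion which is invertible, invariant under the expanding self-covering, and trivial in some finite cover can be undone by a contact homeomorphism.
\end{thm}

The proof combines Mazur's infinite swindle \cite{Ma} with the use of ever larger finite covers. The latter idea is borrowed from Siebenmann's construction of an exotic homeomorphism of the torus \cite{Si}, and the smooth topology of our examples resembles that of the fake tori of Hsiang--Shaneson and Wall \cite[\S 15A]{Wa}.

\subsection{Changing the smooth structure}

It remains to find an insertion which is smoothly exotic. A compactly supported diffeomorphism of $\R^{12}$ lifts to the cosphere bundle, and the cosphere bundle embeds as a neighborhood of any Legendrian sphere in $\R^{23}$. Hence each such sphere converts smooth disk bundles into bundles of Darboux balls. We show that this multiplies the smoothing invariant by twice the framed bordism class of the sphere. The $h$-principle for Legendrian immersions lets us make this class nonzero at the prime $7$, and the product then turns out to be nonzero for disk bundles derived from Milnor's nontrivial vector bundle with trivial underlying microbundle \cite{Mi}.

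We remark that exotic diffeomorphisms have been brought into symplectic and contact topology before, by Dimitroglou Rizell and Evans \cite{DRE} and by Casals, Keating, and Smith \cite{CKS}. The method of propagating Milnor's exotic sphere to higher homotopy groups of diffeomorphism groups is due to Burghelea and Lashof \cite{BL}; see also Crowley, Schick, and Steimle \cite{CSS}.

\subsection{Outline}

\begin{itemize}
\item Section \ref{sec:background} fixes our conventions and produces the Legendrian sphere.
\item Section \ref{sec:smoothing} states the results we quote from high-dimensional topology, and contains the computation at the prime $7$.
\item Section \ref{sec:insertions} defines insertions and constructs them from bundles.
\item Section \ref{sec:example} describes the particular insertion we use.
\item Section \ref{sec:swindle} proves Theorem \ref{thm:swindle_intro}.
\item Section \ref{sec:exotic} computes the smooth structure and proves Theorem \ref{thm:main}.
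\end{itemize}

\section{Background in contact geometry} \label{sec:background}

All contact structures are cooriented, and all smooth contact maps preserve coorientations. We use Gray stability and the isotropic neighborhood theorem freely; both can be found in \cite{Ge}.

\subsection{Contact homeomorphisms}

\begin{defn}
A homeomorphism $h \colon M' \to M$ of contact manifolds is a \textbf{contact homeomorphism} if every point of $M'$ has a neighborhood on which $h$ is a uniform limit of contact embeddings, and the same holds for $h^{-1}$.
\end{defn}

\begin{rmk}
For self-maps of a fixed contact manifold, the term is often reserved for global limits of contactomorphisms. The local notion is the one which defines a pseudogroup, and the only one for which Question \ref{q:main} has content.
\end{rmk}

\subsection{Neighborhoods of isotropic submanifolds}

Let $Z$ be a closed connected manifold. On $T^*Z \times \C^b$, with coordinates $(q,p,y)$, let $\lambda$ be the sum of $p\,dq$ and the radial Liouville form. Its Liouville vector field $\mathcal{L} = p\partial_p + \frac12 y\partial_y$ has a complete flow $\phi^s$. Set
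$$U = \left(T^*Z \times \C^b \times \R,\ \ker(dz+\lambda)\right).$$
A neighborhood of $Z_0 = \{p=0,\ y=0,\ z=0\}$ is the model for a neighborhood of any isotropic copy of $Z$ with trivial conformal symplectic normal bundle. The translations in $z$ and the \textbf{dilations} $(v,z) \mapsto (\phi^s(v),e^sz)$ are contactomorphisms of $U$. Dilations move any compact set into any neighborhood of $Z_0$.

For an open interval $I \subset \R$, we call $U_I = \{z \in I\}$ a \textbf{slab}. The next lemma is familiar from Giroux's theory of convex hypersurfaces \cite{Gi}.

\begin{lem} \label{lem:slab}
For any compact set $C \subset U_I$, there is a contactomorphism $U \to U_I$ which is the identity near $C$.
\end{lem}
\begin{proof}
Choose an increasing diffeomorphism $\chi \colon \R \to I$ which is the identity near $z(C)$. Since $\lambda(\mathcal{L}) = 0$, the map $(v,z) \mapsto (\phi^{\log \chi'(z)}(v),\chi(z))$ multiplies $dz+\lambda$ by $\chi'(z)$.
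\end{proof}

\subsection{A Legendrian sphere}

Give $\R^{23} = \C^{11} \times \R$ its standard contact form $\alpha_0 = dz + \lambda$. The cosphere bundle $S^*\R^{12} = \R^{12} \times S^{11}$ is contactomorphic to the cosphere bundle of an arbitrarily small ball, and so to arbitrarily small neighborhoods of a Legendrian fiber. Hence every Legendrian embedding $S^{11} \to \R^{23}$ extends to a contact embedding
$$\iota \colon S^*\R^{12} \to \R^{23}.$$
Writing $^+$ for one-point compactification, we obtain a Pontryagin--Thom map
$$J_\iota \colon S^{23} \longrightarrow (\R^{12} \times S^{11})^+ \longrightarrow S^{12}.$$
Its stable class lies in $\pi_{11}^s \cong \Z/504$, whose $7$-primary part is $\Z/7$.

\begin{lem} \label{lem:legendrian}
The embedding $\iota$ can be chosen so that the stable class of $J_\iota$ has nonzero $7$-primary part.
\end{lem}
\begin{proof}
A Legendrian immersion $S^{11} \to \R^{23}$ trivializes $TS^{11} \otimes \C$. By the $h$-principle for Legendrian immersions \cite[\S 16.1]{EM}, every homotopy class of trivializations occurs, and a generic Legendrian immersion is embedded. So we may choose $\iota_0$ and $\iota_1$ whose trivializations differ by a generator $\gamma$ of $\pi_{11}U(11) \cong \Z$.

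The stable class of $J_{\iota}$ is represented by $S^{11}$ with the stable framing $d\iota \colon \R^{12} \oplus TS^{11} \cong \R^{23}$. For $\iota_0$ and $\iota_1$ these framings differ by the image of $\gamma$ in $\pi_{11}O \cong \Z$, which generates a subgroup of index at most two. The $J$-homomorphism $\pi_{11}O \to \pi_{11}^s$ is onto. Hence $J_{\iota_0}$ and $J_{\iota_1}$ have different $7$-primary parts.
\end{proof}

We fix such an $\iota$ and write $J = J_\iota$. The fibers of $S^*\R^{12}$ are compact. Lifting to the cosphere bundle, conjugating by $\iota$, and extending by the identity therefore defines a homomorphism of compactly supported groups
$$\iota_* \colon \Diff_c(\R^{12}) \to \Cont_c(\R^{23}).$$

\section{Recollections of smoothing theory} \label{sec:smoothing}

This section involves no contact geometry. After stating the theorems we need, we use them to construct certain disk bundles over the Moore spaces
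$$P^k = S^{k-1} \cup_7 e^k,$$
and to show that their smoothing invariants survive multiplication by $J$.

\subsection{Smoothings}

A \textbf{smoothing} of a smooth manifold $Y$ is a smooth manifold $Y'$ with a homeomorphism $Y' \to Y$. The homeomorphism gives a stable topological trivialization of the virtual vector bundle $TY' - TY$, and hence a \textbf{class} in $[Y,\Top/O]$. This set is an abelian group under Whitney sum. If the homeomorphism is a diffeomorphism near a closed set $A$, the class is defined relative to $A$. It is natural under restriction to open subsets and to the boundary, and under taking the product with $\R$.

\begin{thm}[Kirby--Siebenmann {\cite[Essays I and IV]{KS}}] \label{thm:KS}
If $\dim Y \geq 6$, every element of $[Y,\Top/O]$ is the class of a smoothing, and smoothings with the same class are diffeomorphic.
\end{thm}

\begin{thm}[Farrell--Hsiang \cite{FH}, Wall {\cite[\S 15B]{Wa}}] \label{thm:rigid}
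Let $Z$ be a closed nilmanifold. Then $\mathrm{Wh}(\pi_1Z) = 0$. If $\dim Z + k \geq 6$, then a self-homotopy equivalence of $Z \times D^k$ which restricts to a homeomorphism of the boundary is homotopic, relative to the boundary, to a homeomorphism.
\end{thm}

\subsection{Disk bundles over Moore spaces}

Let $E$ be an $\R^{12}$-bundle with structure group $\Diff_\partial(D^{12}) \subset \Diff_c(\R^{12})$ over a finite complex $B$, trivialized over a base point. By the Alexander trick, $E$ has a compactly supported topological trivialization. This trivializes the vertical tangent bundle as a microbundle, and so defines an element
$$x(E) \in [B \wedge S^{12},\Top/O]$$
whose image in $\wt{KO}(B \wedge S^{12})$ is the vertical tangent bundle. We use four classical facts.

\begin{itemize}
\item There is a weak equivalence $B\Diff_\partial(D^{12}) \simeq \Omega^{12}_0(\Top(12)/O(12))$, under which the map to $\Omega^{12}BO(12)$ records the vertical tangent bundle. This is Morlet's theorem; see \cite{BL} and \cite[Essay V]{KS}.
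\item The map $\Top(12)/O(12) \to \Top/O$ is $12$-connected \cite[Essay V, \S 5]{KS}.
\item The generator of $\wt{KO}(P^8) \cong \Z/7$ is stably topologically trivial \cite[\S 9]{Mi}.
\item For $k \geq 8$ there is a map $P^{k+12} \to P^k$ inducing an isomorphism on $K$-theory, and hence on $KO$-theory. This is the Adams map \cite{Ad}, desuspended in \cite{CN}.
\end{itemize}

For the rest of the paper, fix an integer $l \geq 1$, and set
$$r = 12l-6, \qquad P = P^{r+2}.$$

\begin{prop} \label{prop:bundle}
There is a bundle $E_P$ over $P$, with structure group $\Diff_\partial(D^{12})$, whose vertical tangent bundle is nonzero in $\wt{KO}(P \wedge S^{12})$.
\end{prop}
\begin{proof}
By the second and third facts, the generator of $\wt{KO}(P^8)$ lifts to a map $P^8 \to \Top(12)/O(12)$. Precompose with $l$ Adams maps to obtain a map from $P^{12l+8} = P \wedge S^{12}$ which is still essential in $BO$. Now apply the first fact to its adjoint.
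\end{proof}

\subsection{A computation at the prime 7}

Sullivan \cite[Chapter 6]{Su} constructed a natural and stable Thom class $\Delta$ in $KO[\frac12]$ for oriented topological bundles; see also \cite[Chapter 5]{MM}. Its Pontryagin character $\ph \Delta$ is the cohomological Thom class divided by the Hirzebruch $L$-class. For a bundle $\eta$ of rank $8k$ over a finite complex, define
$$\varrho(\eta) \in 1 + \wt{KO} \otimes \Z_{(7)} \qquad \text{by} \qquad \psi^2\Delta = 2^{4k}\varrho(\eta)\Delta.$$
This is a stable characteristic class, equal to $1$ on stably topologically trivial bundles. For a vector bundle with formal Pontryagin roots $x_i$,
\begin{equation} \label{eq:rho}
\ph \varrho(\eta) = \prod_i \frac{\tanh 2x_i}{2\tanh x_i} = \prod_i \frac{\cosh^2 x_i}{\cosh 2x_i}.
\end{equation}

\begin{prop} \label{prop:nonzero}
The element $2(\id \wedge J)^*x(E_P) \in [P \wedge S^{23},\Top/O]$ is nonzero.
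\end{prop}
\begin{proof}
The group in question is annihilated by a power of $7$, so we may ignore the factor $2$. Let $C_J = S^{12} \cup_J e^{24}$. If the element vanishes, then $x(E_P)$ extends over $P \wedge C_J$. We obtain a stable vector bundle $\eta$ over $P \wedge C_J$ which is topologically trivial, but whose restriction to $P \wedge S^{12}$ is nonzero in $\wt{KO}$. We will show that the second property forces $\varrho(\eta) \neq 1$. All groups below are localized at $7$. \\

\noindent
\textbf{\emph{Step 1}} The group $\wt{KO}(P \wedge C_J)$. \\

Put $a = 3l+2$ and $Q = S^{r+2} \wedge C_J = S^{4a} \cup e^{4a+12}$. Let $u_1,u_2$ be the cohomology classes of the two cells. The group $\wt{KO}(Q)$ is free on generators $\xi_1,\xi_2$ with
$$\ph \xi_1 = u_1 + \epsilon u_2, \qquad \ph \xi_2 = u_2.$$
Here $\epsilon$ represents the $e$-invariant of $J$, which detects the $7$-primary part of $\pi_{11}^s$ \cite{Ad}. By Lemma \ref{lem:legendrian}, $7\epsilon$ is a unit in $\Z_{(7)}$.

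The complex $S^{r+1} \wedge C_J$ has only odd-dimensional cells apart from its base point, so its $\wt{KO}$ vanishes. Hence the pinch map $P \wedge C_J \to Q$ identifies $\wt{KO}(P \wedge C_J)$ with $\wt{KO}(Q)/7$. Thus $\eta$ is pulled back from some $n_1\xi_1 + n_2\xi_2$, and our assumption says that $7 \nmid n_1$. \\

\noindent
\textbf{\emph{Step 2}} The class $\varrho$ on $Q$. \\

Write $\log\cosh x = \sum_{j \geq 1} c_jx^{2j}/(2j)!$, so that $c_j = 2^{2j}(2^{2j}-1)B_{2j}/2j$. The degree $4j$ part of the Pontryagin character is $\ph_j = 2\sum_i x_i^{2j}/(2j)!$. Products vanish on the suspension $Q$, so taking the logarithm of \eqref{eq:rho} gives
$$\ph(\varrho(\xi) - 1) = \sum_j \mu_j \ph_j\xi, \qquad \mu_j = (1-2^{2j-1})c_j.$$
Since $\ph$ is injective on $\wt{KO}(Q)$, it follows that
\begin{equation} \label{eq:matrix}
\varrho(n_1\xi_1+n_2\xi_2) - 1 = n_1\mu_a\xi_1 + \left(n_1\epsilon(\mu_{a+3}-\mu_a) + n_2\mu_{a+3}\right)\xi_2.
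\end{equation}

\noindent
\textbf{\emph{Step 3}} The congruence. \\

Let $j = 3i+2$. Kummer's congruence gives $c_j \equiv c_2 = -2 \pmod 7$. Also $2^{2j-1} = 8^{2i+1} \equiv 1+7(2i+1) \pmod{49}$. Therefore
$$\mu_{3i+2} \equiv 14(2i+1) \pmod{49}.$$
So $\mu_a$ and $\mu_{a+3}$ are divisible by $7$, while $\mu_{a+3}-\mu_a \equiv 28 \pmod{49}$. Modulo $7$, the right side of \eqref{eq:matrix} equals $4n_1(7\epsilon)\xi_2$, which is nonzero. Hence $\varrho(\eta) \neq 1$.
\end{proof}

\section{Insertions} \label{sec:insertions}

We now set up the operation which will turn $M$ into $M'$. From here on $Z$ is a closed nilmanifold. We trivialize $T^*Z$ by left-invariant forms, so that $U = Z \times \R^n$ as a manifold, and we assume $n \geq 3$. A \textbf{tube} is a subset $Z \times D$, where $D \subset \R^n$ is a compact convex domain with smooth boundary.

\subsection{Basics of insertions}

\begin{defn}
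An \textbf{insertion} is a contact manifold $V$ obtained from $U$ by removing a tube, called its \textbf{support}, and gluing in a compact connected contact manifold with the same boundary germ. We require the inclusion of the boundary into the new piece to be an isomorphism on $\pi_1$. An \textbf{isomorphism} of insertions is a contactomorphism which is the identity outside some tube. An insertion is \textbf{trivial} if it is isomorphic to $U$.
\end{defn}

The condition on $\pi_1$ ensures that a covering of $Z$ determines a covering of every insertion. It also ensures that a map between insertions which is the identity outside a tube has a unique lift with the same property.

\begin{lem} \label{lem:moves}
Translating or dilating an insertion does not change its isomorphism class. If two insertions supported in a slab $U_I$ are isomorphic, then there is an isomorphism between them which is the identity outside a tube in $U_I$.
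\end{lem}
\begin{proof}
Translations and dilations are time-one maps of contact flows. Cutting off the Hamiltonian far from the trace of the support gives the first claim. For the second, apply Lemma \ref{lem:slab} to a compact set containing both supports. The resulting map extends by the identity to a contactomorphism from each insertion onto its part over $U_I$. Conjugate the given isomorphism by these maps, and extend by the identity.
\end{proof}

\begin{defn}
Given insertions $V$ and $V'$, translate them so that $V$ is supported in $\{z>c\}$ and $V'$ in $\{z<c\}$ for some $c$, and perform both replacements. The result is the \textbf{product} $V \cdot V'$. We call $V$ \textbf{invertible} if $V \cdot V'$ and $V' \cdot V$ are trivial for some $V'$.
\end{defn}

By Lemma \ref{lem:moves}, the isomorphism class of $V \cdot V'$ depends only on the classes of $V$ and $V'$.

\subsection{Insertions from bundles}

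Let $X = T^*Z \times \C^c$, and take $b = c+11$. Then $U = X \times \R^{23}$, with contact form $\lambda + \alpha_0$.

\begin{defn}
A \textbf{contact bundle} is a smooth fiber bundle $F \to X$ with fiber $\R^{23}$, with a smooth family of contact structures on the fibers, and with an identification of all this data with the product $X \times (\R^{23},\ker\alpha_0)$ outside a compact subset of the total space. Two contact bundles are \textbf{homotopic} if they are the ends of such a bundle over $X \times [0,1]$.
\end{defn}

We put a contact structure on $F$ by adding a large multiple of a Liouville form on the base, in the manner of Thurston; compare Lerman \cite{Le}. One extra precaution is needed, because the fiberwise contact forms must vary slowly along the Liouville flow.

\begin{prop} \label{prop:insertion}
A contact bundle $F$ determines an isomorphism class of insertions $V(F)$, with underlying manifold $F$. This class depends only on the homotopy class of $F$, is trivial for the product bundle, and is compatible with pullback to finite covers of $Z$.
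\end{prop}
\begin{proof}
There are three steps. \\

\noindent
\textbf{\emph{Step 1}} We slow down the Liouville field. \\

Choose a metric on $Z$, and let $\rho = |p|^2+|y|^4$, so that $d\rho(\mathcal{L}) = 2\rho$. For $0 < \delta \leq 1$, define $f_\delta \colon X \to X$ by
$$f_\delta(v) = \phi^{\kappa(v)}(v), \qquad \kappa = -\tfrac{1-\delta}{2}\log(1+\rho/\delta).$$
Then $\rho \circ f_\delta = \rho(1+\rho/\delta)^{\delta-1}$, which is a diffeomorphism of $[0,\infty)$ as a function of $\rho$. So $f_\delta$ is a diffeomorphism, and $f_1 = \id$. We have
$$df_\delta(\mathcal{L}) = \frac{\delta(1+\rho)}{\delta+\rho}\,\mathcal{L} \circ f_\delta.$$
The coefficient is at most $1$ everywhere, and at most $\sqrt{\delta}+\delta$ where $\rho \geq \sqrt\delta$. Where $\rho \leq \sqrt\delta$ we have $\rho \circ f_\delta \leq \sqrt\delta$, so $\mathcal{L} \circ f_\delta$ is itself small. Hence the Liouville field $\mathcal{L}_\delta$ of $\lambda_\delta = (f_\delta)_*\lambda$ tends to zero uniformly on compact sets as $\delta \to 0$. \\

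\noindent
\textbf{\emph{Step 2}} We construct a contact form. \\

Choose a $1$-form $\theta$ on $F$ which restricts to a positive contact form for the given structure on each fiber, and which equals $\alpha_0$ outside a compact set. Let $R$ be the fiberwise Reeb field. The $1$-form $d\theta(\cdot,R)$ has compact support and vanishes on vertical vectors. So for a lift $\wt{\mathcal{L}}_\delta$ of $\mathcal{L}_\delta$, the function $d\theta(\wt{\mathcal{L}}_\delta,R)$ is independent of the lift, and it is everywhere less than $1$ once $\delta$ is small.

Let $\alpha = \theta + K\lambda_\delta$ with $K>0$. Write $\dim X = 2j$ and $\Omega = (d\lambda_\delta)^j$. The form $\alpha \wedge d\alpha^{j+11}$ is a polynomial in $K$ of degree at most $j$. The coefficient of $K^j$ is $\binom{j+11}{j}$ times
$$\theta \wedge d\theta^{11} \wedge \Omega + \tfrac{1}{12}\,(i_{\mathcal{L}_\delta}\Omega) \wedge d\theta^{12} = \left(1 - d\theta(\wt{\mathcal{L}}_\delta,R)\right)\theta \wedge d\theta^{11} \wedge \Omega.$$
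To see the equality, contract the identity $\Omega \wedge d\theta^{12} = 0$ with $\wt{\mathcal{L}}_\delta$. The right side is a volume form. Outside a compact set, $\alpha = \alpha_0 + K\lambda_\delta$ is contact for every $K$. Therefore $\alpha$ is contact on all of $F$ for large $K$.

The diffeomorphism $f_\delta \circ \phi^{-\log K}$ of $X$ pulls $K\lambda_\delta$ back to $\lambda$. It identifies $(F,\ker\alpha)$ with $U$ outside a tube, and this is the insertion $V(F)$. \\

\noindent
\textbf{\emph{Step 3}} The choices do not matter. \\

The metric and the form $\theta$ range over convex sets. Along any compact path of metrics, forms, and bundles, a single upper bound on $\delta$ suffices. For $\delta$ in a compact interval below this bound, a single lower bound on $K$ suffices. So any two sets of choices, for homotopic bundles, are joined by a smooth path of insertions supported in one tube. Ehresmann's theorem and Gray stability give an isomorphism. For the product bundle we may take $\theta = \alpha_0$. On a finite cover we may pull back all of the choices.
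\end{proof}

Write $X = Z \times \R^{k-1} \times \R$. A smooth compactly supported family $g \colon Z \times \R^{k-1} \to \Cont_c(\R^{23})$ is the clutching function of a contact bundle $F_g$, obtained by gluing product bundles over the two halves of $X$. A smooth compactly supported homotopy of $g$ gives a homotopy of $F_g$.

\begin{lem} \label{lem:invertible}
The insertion $V(F_g)$ is invertible.
\end{lem}
\begin{proof}
Let $g'$ be a second family, and let $\tau$ be a large downward translation in $z$. The family $g\,\tau g'\tau^{-1}$ consists of two parts supported in disjoint slabs. Choosing $\theta$ separately in the two slabs shows that the corresponding insertion is $V(F_g) \cdot V(F_{g'})$. Deforming $\tau$ to the identity gives $V(F_g) \cdot V(F_{g'}) \cong V(F_{gg'})$. So $V(F_{g^{-1}})$ is an inverse.
\end{proof}

\section{A self-similar insertion} \label{sec:example}

Next we choose $Z$ so that the bundle of Proposition \ref{prop:bundle} can be spread over $X$ in a way which is invariant under an expanding map.

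\subsection{The nilmanifold}

Let $N$ be the quotient of the three-dimensional Heisenberg group by the lattice
$$\Gamma = \langle \gamma_1,\gamma_2,\zeta \mid [\gamma_1,\gamma_2] = \zeta^7,\ \zeta \text{ central} \rangle.$$
Then $H_1(N) \cong \Z^2 \oplus \Z/7$, with torsion generated by $\zeta$. Define $t \in H^1(N;\Z/7)$ by $t(\gamma_i) = 0$ and $t(\zeta) = 1$. The automorphism of the Heisenberg group with eigenvalues $8,8,64$ induces a self-covering $e$ of $N$, with $\gamma_i \mapsto \gamma_i^8$ and $\zeta \mapsto \zeta^{64}$. Since $64 \equiv 1 \pmod 7$, we have $e^*t = t$.

Fix an even integer $d$ with $4 \leq d \leq r$, and set
$$Z = N \times T^{d-3}, \qquad c = (r-d)/2.$$
Then $X = Z \times \R^r$ and $U = Z \times \R^{r+23}$. Extend $e$ to $Z$ using multiplication by $8$ on the torus. We also write $e$ for the self-coverings of $X$ and $U$ given by the cotangent lift on $T^*Z$ and the identity on the other factors. The latter is a local contactomorphism.

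\subsection{The bundle}

The homotopy groups of $P = P^{r+2}$ are $7$-torsion. The first nonzero one is $\pi_{r+1}P = \Z/7$. Since $r \geq 6$, the next two are in the stable range, and so they vanish. For any closed $3$-manifold $N'$, obstruction theory therefore gives a natural bijection
\begin{equation} \label{eq:maps}
[S^r \wedge N'_+,P] \cong H^1(N';\Z/7).
\end{equation}
Let
$$w \colon X^+ = S^r \wedge Z_+ \longrightarrow S^r \wedge N_+ \longrightarrow P$$
be the projection followed by the map corresponding to $t$.

\begin{lem} \label{lem:section}
There is a map $\sigma \colon P \to X^+$ such that $w \circ \sigma$ is a homotopy equivalence.
\end{lem}
\begin{proof}
We have $X^+ \simeq S^r \vee (S^r \wedge Z)$ and $\pi_{r+1}(S^r \wedge Z) \cong H_1(Z)$. The element $\zeta$ of this group has order $7$, so it extends to a map $\sigma$ on $P$. Since $t(\zeta) = 1$, the composite $w \circ \sigma$ is an isomorphism on homology.
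\end{proof}

Let $E = w^*E_P$, an $\R^{12}$-bundle over $X$ trivialized outside a compact set. It has a clutching function $\psi \colon Z \times \R^{r-1} \to \Diff_c(\R^{12})$. By approximation, we may take $\psi$, and any homotopy of such functions, to be smooth. Define
$$F = F_{\iota_* \circ \psi}, \qquad V = V(F).$$
In other words, $F$ is obtained from $X \times \R^{23}$ by replacing $X \times \iota(S^*\R^{12})$ with the fiberwise cosphere bundle of $E$.

\begin{prop} \label{prop:properties}
The insertion $V$ is invertible, satisfies $e^*V \cong V$, and becomes trivial over a $7$-fold cover of $Z$.
\end{prop}
\begin{proof}
The first claim is Lemma \ref{lem:invertible}. On $X = Z \times \R^r$, the map $e$ acts on the second factor by a positive diagonal matrix, which we may deform to the identity. Since $e^*t = t$, the bijection \eqref{eq:maps} shows that $w \circ e \simeq w$. It also shows that $w$ becomes null-homotopic over the cover corresponding to $\ker t$. These homotopies give homotopies of clutching functions. Apply $\iota_*$, and then Proposition \ref{prop:insertion}.
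\end{proof}

\section{The infinite swindle} \label{sec:swindle}

In this section $V$ may be any insertion along the nilmanifold $Z$ of Section \ref{sec:example}. We give $U = Z \times \R^{r+23}$ the product of a left-invariant metric and a Euclidean metric, chosen so that the eigenspaces of $e$ are orthogonal. Universal covers and lifts to them are marked with a tilde.

\begin{thm}[= Theorem \ref{thm:swindle_intro}] \label{thm:swindle}
Suppose that $V$ is invertible, that $e^*V \cong V$, and that $V$ becomes trivial over a finite cover of $Z$. Then there is a homeomorphism $h \colon V \to U$ such that:
\begin{itemize}
\item $h$ is the identity outside a tube, and is a contactomorphism away from a closed isotropic submanifold;
\item $\wt{h}$ is a uniform limit of contactomorphisms $\wt{V} \to \wt{U}$, all equal to the identity outside the preimage of one tube.
\end{itemize}
In particular, $h$ is a contact homeomorphism.
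\end{thm}

\begin{proof}
Let $S \colon U \to U$ be the covering $e$ followed by the dilation which multiplies $z$ by $100$. The covering $e$ contracts the $p$-coordinates by a factor of at most $64$, and the dilation multiplies them by $100$. All other directions are expanded by a factor of at least $8$. Thus $\wt{S}$ is a contactomorphism of $\wt{U}$ whose inverse has Lipschitz constant $\nu = 0.64$. \\

\noindent
\textbf{\emph{Step 1}} Pulling back by $S$ brings maps together. \\

Let $W$ be an insertion, and let $f_0,f_1 \colon W \to U$ be continuous maps equal to the identity outside a tube. The distance between $\wt{f}_0$ and $\wt{f}_1$ is a $\pi_1Z$-invariant function on $\wt{W}$ which descends to a compactly supported function on $W$. So it is bounded by a constant $C$. Pulling back by $S^k$ gives two maps $(S^k)^*W \to U$, whose lifts are $\wt{S}^{-k}\wt{f}_0$ and $\wt{S}^{-k}\wt{f}_1$. These are at distance at most $C\nu^k$.

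We will apply this to finitely many pairs of maps, and we write $C$ for any constant independent of $k$. All estimates below hold on universal covers.

Every insertion has a \textbf{position map} $\pi \colon W \to U$, meaning a continuous map which is the identity outside the support and sends the inserted piece into the tube it replaced. Such a map exists because tubes are aspherical. \\

\noindent
\textbf{\emph{Step 2}} We cancel an infinite stack in two ways. \\

Let $V'$ be an inverse of $V$. By Lemma \ref{lem:moves}, we may assume that $V$ is supported in the slab $U_{(20,30)}$ and $V'$ in $U_{(2,3)}$. Put
$$V_k = (S^k)^*V, \qquad V_k' = (S^k)^*V'.$$
The supports of $V_0,V_0',V_1,V_1',\ldots$ lie in disjoint slabs, in descending order, and they converge to $Z_0$. Performing all of these replacements in $U \setminus Z_0$ gives a smooth contact manifold $W_\infty$. Choose position maps for $V$ and $V'$. Their pullbacks define a map $\pi \colon W_\infty \to U \setminus Z_0$, and a position map on every finite part of the stack.

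We have $V_1 \cong e^*V \cong V$. Hence both $V_0 \cdot V_0'$ and $V_0' \cdot V_1$ are trivial. By Lemma \ref{lem:moves}, there are isomorphisms
$$a_0 \colon V_0 \cdot V_0' \to U, \qquad b_0 \colon V_0' \cdot V_1 \to U$$
which are the identity outside tubes $A_0 \subset U_{(1,40)}$ and $B_0 \subset U_{(0.1,4)}$ respectively. We take these tubes to contain the supports of the insertions involved. Let $a_k$ and $b_k$ be the pullbacks by $S^k$. They are supported over the tubes $A_k = S^{-k}(A_0)$ and $B_k = S^{-k}(B_0)$, which lie within distance $C\nu^k$ of $Z_0$.

The tubes $A_k$ are pairwise disjoint, and $A_k$ meets only the supports of $V_k$ and $V_k'$. The tubes $B_k$ are pairwise disjoint, and $B_k$ meets only the supports of $V_k'$ and $V_{k+1}$. So the $a_k$ and the $b_k$ assemble into contactomorphisms
$$a \colon W_\infty \to U \setminus Z_0, \qquad b \colon W_\infty \to V \setminus Z_0.$$
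Define $h = a \circ b^{-1}$ on $V \setminus Z_0$, and let $h$ be the identity on $Z_0$.

By Step 1, $a$ is within $C\nu^k$ of $\pi$ over $A_k$, and $b$ is within $C\nu^k$ of $\pi$ over $B_k$. Elsewhere near $Z_0$, these maps agree with $\pi$. A small neighborhood of $Z_0$ meets only tubes of large index. So the distance from $v$ to $h(v)$ tends to zero as $v$ approaches $Z_0$, and the same holds for $h^{-1}$. Thus $h$ is a homeomorphism with the first stated property. \\

\noindent
\textbf{\emph{Step 3}} We approximate $\wt{h}$. \\

Let $W_k$ be the finite stack consisting of $V_0,V_0',\ldots,V_{k-1}',V_k$. The maps $b_0,\ldots,b_{k-1}$ give an isomorphism $W_k \to V$, and the maps $a_0,\ldots,a_{k-1}$ give an isomorphism $W_k \to V_k$. Together they give an isomorphism $g_k \colon V \to V_k$.

We claim that $\pi g_k$ is within $C\nu^k$ of $h$ for $k \geq 2$. Suppose first that $v$ lies in none of the tubes $B_i$ with $i \geq k-1$, and in none of the tubes $A_i$ with $i \geq k$. Then $\pi g_k(v)$ and $h(v)$ are computed by the same maps, so they are equal. Otherwise, both are computed using only maps of index at least $k-1$, and so both lie within $C\nu^k$ of $v$. This proves the claim.

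Finally, a trivialization of $V$ over a finite cover lifts to a contactomorphism $\tau \colon \wt{V} \to \wt{U}$. As in Step 1, it lies at bounded distance from $\wt{\pi}$. Identifying $\wt{V}_k$ with $\wt{V}$, we see that the contactomorphism $\tau_k = \wt{S}^{-k}\tau \colon \wt{V}_k \to \wt{U}$ is within $C\nu^k$ of the lifted position map of $V_k$. Hence the contactomorphisms $\tau_k \circ \wt{g}_k$ converge uniformly to $\wt{h}$, and they are all the identity outside the preimage of one tube.

The map $\wt{h}^{-1}$ is uniformly continuous, so the inverses converge uniformly as well. Restricting to small balls and projecting shows that $h$ is a contact homeomorphism.
\end{proof}

\section{The exotic smooth structure} \label{sec:exotic}

We return to the insertion $V$ of Section \ref{sec:example}. Let
$$M = Z \times S^{r+23}$$
be the contact boundary of the unit disk bundle $Z \times D^{r+24}$ in the subcritical Weinstein manifold $T^*Z \times \C^{c+12}$. For a unit vector $y_0 \in \C^{c+12}$, the submanifold $Z \times \{y_0\} \subset M$ is isotropic, with trivial conformal symplectic normal bundle. So a neighborhood of it is contactomorphic to a neighborhood of $Z_0$ in $U$. We take this neighborhood to be disjoint from $Z_- = Z \times \{-y_0\}$.

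After a dilation, this neighborhood contains the support of $V$ and the tubes in Theorem \ref{thm:swindle}, and its preimage in the $7$-fold cover contains the support of the trivialization from Proposition \ref{prop:properties}. Let $M'$ be the closed contact manifold obtained by inserting $V$ into $M$.

\subsection{The smoothing class}

Let $\mathrm{col} \colon M \to U^+ = X^+ \wedge S^{23}$ be the map which collapses the complement of a tubular neighborhood of $Z \times \{y_0\}$. Define
$$u = 2\,\mathrm{col}^*(w \wedge J)^*x(E_P) \in [M,\Top/O],$$
and let $M_u$ be a smoothing of $M$ with class $u$.

\begin{prop} \label{prop:class}
The manifold $M'$ is diffeomorphic to $M_u$.
\end{prop}
\begin{proof}
The dilation, and the reparametrization of $X$ in Proposition \ref{prop:insertion}, are isotopic to the identity, so we ignore them. Let $Y = X \times \R^{12}$. Pulling back the Alexander trivialization of $E_P$ gives a fiberwise homeomorphism $\eta \colon E \to Y$ which is the identity outside a compact set. The associated invariant is
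$$x = (w \wedge \id)^*x(E_P) \in [Y^+,\Top/O].$$

\noindent
\textbf{\emph{Step 1}} The vertical tangent bundle, as a manifold, has class $2x$. \\

Let $T \to E$ be the vertical tangent bundle. The fiberwise exponential map identifies a neighborhood of its zero section with a neighborhood of the diagonal in $E \times_X E$. Compose $\eta \times \eta$ with the diffeomorphism
$$X \times \R^{12} \times \R^{12} \to Y \times \R^{12}, \qquad (v,s,s') \mapsto (v,s,s'-s).$$
This is a trivialization of $T$ as a microbundle, standard outside a compact subset of $Y$. By the Kister--Mazur theorem \cite{Ki}, its germ is isotopic to that of a bundle homeomorphism
$$\Phi \colon T \to Y \times \R^{12}$$
which covers $\eta$ and preserves zero sections. Both $\Phi$ and the isotopy are standard outside a compact subset of $Y$.

The class of the smoothing $\Phi$ is determined by its restriction to the zero section, where we may compute with $\eta \times \eta$. Along the diagonal, the tangent bundle of $E \times_X E$ is $TX \oplus T \oplus T$. The homeomorphism $\eta \times \eta$ trivializes each copy of $T$ in the way which defines $x$. So the class of $\Phi$ is the pullback of $2x$. \\

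\noindent
\textbf{\emph{Step 2}} We remove the zero section. \\

The complement of the zero section in $T$ is the product of $\R$ with the fiberwise cosphere bundle of $E$. The map $\Phi$ takes it homeomorphically onto
$$Y \times (\R^{12} \setminus 0) = X \times S^*\R^{12} \times \R,$$
and is the identity outside the product of a compact set with $\R$. Extending by the identity gives a homeomorphism $M' \times \R \to M \times \R$. Its class is the pullback of $2x$ under
$$M \times \R \to M \to X^+ \wedge S^{23} \to X^+ \wedge (\R^{12} \times S^{11})^+ \to X^+ \wedge S^{12}.$$
The last two arrows compose to $\id \wedge J$, so this class is $u$. By Theorem \ref{thm:KS}, $M' \times \R$ is diffeomorphic to $M_u \times \R$. Hence $M'$ and $M_u$ are smoothly $h$-cobordant. They are diffeomorphic because $\mathrm{Wh}(\pi_1Z) = 0$.
\end{proof}

\begin{lem} \label{lem:u}
The class $u$ is nonzero, and its restriction to $Z_-$ is zero.
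\end{lem}
\begin{proof}
The map $\mathrm{col}$ sends $Z_-$ to the base point, and it induces a homotopy equivalence $M/Z_- \to U^+$. Since $Z_-$ is a retract of $M$, the Puppe sequence shows that $\mathrm{col}^*$ is injective. It remains to see that $2(w \wedge J)^*x(E_P)$ is nonzero. Pull it back by $\sigma \wedge \id$, with $\sigma$ as in Lemma \ref{lem:section}. Up to a self-equivalence of $P \wedge S^{23}$, the result is the element of Proposition \ref{prop:nonzero}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

A smoothing with nonzero class may still be abstractly diffeomorphic to the standard one. The fundamental group rules this out here.

\begin{prop} \label{prop:not_diffeo}
The manifolds $M_u$ and $M$ are not diffeomorphic.
\end{prop}
\begin{proof}
Suppose they are. A diffeomorphism $M \to M_u$ followed by the given homeomorphism $M_u \to M$ is a self-homeomorphism $f$ of $M$ which, viewed as a smoothing, has class $u$. Let $D = Z \times D^{r+24}$. This manifold is aspherical, and the inclusion of its boundary $M$ is an isomorphism on $\pi_1$. So $f$ extends to a self-homotopy equivalence of $D$, which we may take to be a homeomorphism by Theorem \ref{thm:rigid}.

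This homeomorphism is a smoothing of $D$. Its class in $[D,\Top/O]$ restricts to $u$ on $M$, and hence to zero on $Z_-$. The inclusion $Z_- \to D$ is a homotopy equivalence, so the class is zero. Thus $u = 0$, contradicting Lemma \ref{lem:u}.
\end{proof}

\begin{thm}[= Theorem \ref{thm:main}] \label{thm:main_body}
The closed contact manifolds $M$ and $M'$ are contact homeomorphic but not diffeomorphic, and they have the four further properties listed in Theorem \ref{thm:main}. Such pairs exist in dimensions $33$ and $35$ and in every odd dimension at least $45$.
\end{thm}
\begin{proof}
By Proposition \ref{prop:properties}, Theorem \ref{thm:swindle} applies to $V$. Extend the resulting homeomorphism, and the contactomorphisms approximating its lift, by the identity. This gives the contact homeomorphism $h \colon M' \to M$ with the second and third properties. The first property holds by construction, and the fourth by Proposition \ref{prop:properties}. Propositions \ref{prop:class} and \ref{prop:not_diffeo} show that $M'$ is not diffeomorphic to $M$.

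Finally, $\dim M = 12l+17+d$, where $l \geq 1$ and $d$ is any even integer with $4 \leq d \leq 12l-6$. For $l=1$ this gives $33$ and $35$. For $l \geq 2$ it gives the odd integers from $12l+21$ to $24l+11$, and these ranges cover every odd integer from $45$ on.
\end{proof}

\begin{rmk}
The manifold $M'$ is tight, since it has a Weinstein fillable finite cover. In dimension $33$, the singular set of $h$ is only four-dimensional.
\end{rmk}

\begin{rmk}
We do not expect the dimensions in Theorem \ref{thm:main} to be optimal. Our argument uses the fundamental group both to construct $h$ and to distinguish $M'$ from $M$. It therefore leaves Question \ref{q:main} open for simply connected manifolds, and in particular for the standard contact sphere.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{Ad} J. F. Adams, On the groups $J(X)$. IV, \emph{Topology} 5 (1966), 21--71.

\bibitem{BL} D. Burghelea and R. Lashof, The homotopy type of the space of diffeomorphisms. I, II, \emph{Trans. Amer. Math. Soc.} 196 (1974), 1--50.

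\bibitem{CKS} R. Casals, A. Keating, and I. Smith, Symplectomorphisms of exotic discs, \emph{J. \'Ec. polytech. Math.} 5 (2018), 289--316.

\bibitem{CN} F. R. Cohen and J. A. Neisendorfer, Note on desuspending the Adams map, \emph{Math. Proc. Cambridge Philos. Soc.} 99 (1986), 59--64.

\bibitem{Co} S. Courte, Contact manifolds with exact symplectomorphic symplectizations, \emph{Geom. Topol.} 18 (2014), 1--15.

\bibitem{CSS} D. Crowley, T. Schick, and W. Steimle, The Gromoll filtration, Toda brackets and positive scalar curvature, \emph{J. Topol.} 11 (2018), 1077--1111.

\bibitem{DRE} G. Dimitroglou Rizell and J. D. Evans, Exotic spheres and the topology of symplectomorphism groups, \emph{J. Topol.} 8 (2015), 586--602.

\bibitem{DRS} G. Dimitroglou Rizell and M. G. Sullivan, $C^0$-limits of Legendrians and positive loops, \emph{Compos. Math.} 160 (2024).

\bibitem{El} Y. Eliashberg, A theorem on the structure of wave fronts and its application in symplectic topology, \emph{Funct. Anal. Appl.} 21 (1987), 227--232.

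\bibitem{EM} Y. Eliashberg and N. Mishachev, \emph{Introduction to the $h$-principle}, Grad. Stud. Math. 48, Amer. Math. Soc., 2002.

\bibitem{FH} F. T. Farrell and W. C. Hsiang, The Whitehead group of poly-(finite or cyclic) groups, \emph{J. London Math. Soc.} 24 (1981), 308--324.

\bibitem{Ge} H. Geiges, \emph{An introduction to contact topology}, Cambridge Univ. Press, 2008.

\bibitem{Gi} E. Giroux, Convexit\'e en topologie de contact, \emph{Comment. Math. Helv.} 66 (1991), 637--677.

\bibitem{KS} R. C. Kirby and L. C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Stud. 88, Princeton Univ. Press, 1977.

\bibitem{Ki} J. M. Kister, Microbundles are fibre bundles, \emph{Ann. of Math.} 80 (1964), 190--199.

\bibitem{Le} E. Lerman, Contact fiber bundles, \emph{J. Geom. Phys.} 49 (2004), 52--66.

\bibitem{MM} I. Madsen and R. J. Milgram, \emph{The classifying spaces for surgery and cobordism of manifolds}, Ann. of Math. Stud. 92, Princeton Univ. Press, 1979.

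\bibitem{Ma} B. Mazur, On embeddings of spheres, \emph{Bull. Amer. Math. Soc.} 65 (1959), 59--65.

\bibitem{Mi} J. Milnor, Microbundles. I, \emph{Topology} 3, suppl. 1 (1964), 53--80.

\bibitem{Mu} S. M\"uller, $C^0$-characterization of symplectic and contact embeddings and Lagrangian rigidity, \emph{Internat. J. Math.} 30 (2019).

\bibitem{MS} S. M\"uller and P. Spaeth, Gromov's alternative, Eliashberg's shape invariant, and $C^0$-rigidity of contact diffeomorphisms, \emph{Internat. J. Math.} 25 (2014).

\bibitem{Si} L. C. Siebenmann, Topological manifolds, in \emph{Actes du Congr\`es International des Math\'ematiciens (Nice, 1970)}, Tome 2, 133--163.

\bibitem{St} M. Stoki\'c, New steps in $C^0$ symplectic and contact geometry of smooth submanifolds, arXiv:2202.07996.

\bibitem{Su} D. Sullivan, \emph{Geometric topology: localization, periodicity and Galois symmetry. The 1970 MIT notes}, Springer, 2005.

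\bibitem{Us} M. Usher, Local rigidity, contact homeomorphisms, and conformal factors, \emph{Math. Res. Lett.} 28 (2021).

\bibitem{Wa} C. T. C. Wall, \emph{Surgery on compact manifolds}, second edition, Math. Surveys Monogr. 69, Amer. Math. Soc., 1999.

\end{thebibliography}

\end{document}
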